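\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Calder\'on's problem for H\"older conductivities]{Bilinear restriction estimates and Calder\'on's problem for H\"older conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimensions $n\ge3$, uniqueness in Calder\'on's problem has required conductivities with at least one derivative. We prove uniqueness for conductivities of class $C^\alpha$, for all $\alpha<1$ sufficiently close to $1$. For $n=3,4$ the result is unconditional. For $n\ge5$ we use the Kakeya maximal estimate, which follows from the recently announced proof of the local smoothing conjecture. From that estimate we also deduce uniqueness in $W^{1,n}$, as conjectured by Brown.
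\end{abstract}

\maketitle

\section{Introduction}

\noindent Fix $n\ge3$ and a bounded Lipschitz domain $\Omega\subset\R^n$. A \emph{conductivity} is a positive scalar function $\gamma$ with $\gamma,\gamma^{-1}\in L^\infty(\Omega)$. Its Dirichlet-to-Neumann map is defined by
\[
 \langle\Lambda_\gamma(u|_{\partial\Omega}),v|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v,
 \qquad u,v\in H^1(\Omega),\quad \dv(\gamma\nabla u)=0 .
\]
Calder\'on's problem \cite{C} asks whether $\Lambda_\gamma$ determines $\gamma$.

In the plane the answer is affirmative for every conductivity \cite{AP}. For $n\ge3$, Sylvester and Uhlmann \cite{SU} proved uniqueness for smooth conductivities, and the hypothesis was lowered to $3/2$ derivatives in \cite{B1,PPU,BT}. Haberman and Tataru \cite{HT} reached $C^1$, Caro and Rogers \cite{CR} the Lipschitz class, and Haberman \cite{H} the class $W^{1,n}$ for $n=3,4$. Brown conjectured that $W^{1,n}$ suffices in every dimension, see \cite{BT,H}.

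The problem is tied to Fourier restriction through the operator $e^{-\tau\omega\cdot x}\Delta e^{\tau\omega\cdot x}$, whose symbol vanishes on a sphere of codimension two. One has to estimate products of two waves with frequencies near this sphere. Sharp bilinear restriction estimates are due to Wolff \cite{W} for the cone and to Tao \cite{T2} for elliptic surfaces, and the endpoint for the paraboloid was treated by J.~Lee \cite{JL} and Yang \cite{Y}. Ham, Kwon and Lee \cite{HKL} and Ponce-Vanegas \cite{PV} brought these estimates into Calder\'on's problem. The latter obtained uniqueness in $W^{s,p}$ for $5\le n\le p<\infty$ and $s>1+\frac{n-5}{2p}$.

All of these uniqueness theorems in $n\ge3$ require at least one derivative. This has been regarded as the natural threshold (see \cite{U}), partly because unique continuation fails for matrix coefficients in $C^\alpha$, $\alpha<1$ \cite{Pl,M}. Scalar coefficients are known to behave better with respect to unique continuation, by work of Jeznach \cite{J}. In this paper we show that one derivative is not the threshold for Calder\'on's problem.

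We write $\mathds K(n)$ for the Kakeya maximal estimate: for all $\epsilon>0$ and $L\ge1$,
\begin{equation}\label{K}
 \Big\|\sup_{\mathcal T\parallel\omega}\frac1{|\mathcal T|}\int_{\mathcal T}|h|\Big\|_{L^n_\omega(S^{n-1})}\le C_\epsilon L^{-1+\epsilon}\|h\|_{L^n(\R^n)},
\end{equation}
where $\mathcal T$ runs over the tubes of radius $1$, length $L$ and direction $\omega$.

\begin{thm}\label{thm:main}
Let $n\in\{3,4\}$, or let $n\ge5$ and assume $\mathds K(n)$. There is $\alpha_n<1$, depending only on $n$, with the following property. If $\alpha>\alpha_n$ and $\gamma_1,\gamma_2\in C^\alpha(\overline\Omega)$ are conductivities with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{thm}

\begin{thm}\label{thm:sob}
Assume $\mathds K(n)$. If $\gamma_1,\gamma_2\in W^{1,n}(\Omega)$ are conductivities with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
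\end{thm}

No smallness is assumed. The number $1-\alpha_n$ produced by the proof is very small, and we have not tried to optimize it. The estimate $\mathds K(n)$ is a known consequence of the local smoothing conjecture for the wave equation in $\R^{n+1}$, see \cite{T1,BHS}. A proof of that conjecture in all dimensions has been announced by OpenAI \cite{O}; see \cite{XW} for an exposition. With that result both theorems hold for every $n\ge3$. Since it is very recent and we have not verified it, we keep $\mathds K(n)$ as an explicit hypothesis. For $n=3,4$, Theorem \ref{thm:main} does not use it.

We work in the spaces of \cite{HT} and average over $\tau$ and $\omega$ as in \cite{HT,H}. As in \cite{PPU}, the conductivity is mollified at a scale depending on $\tau$. The mollified conductivity has a Lipschitz norm which grows like a small power of $\tau$, and this causes two difficulties.

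First, the averaged bilinear estimate must gain a power of $\tau$. For $n=3$ a Hilbert--Schmidt bound is enough, and for $n=4$ we use the bilinear restriction theorem in the manner of \cite{HKL,PV}. In higher dimensions \eqref{K} alone just misses. We obtain a gain by combining it with the oscillation of the coefficient and the weighted restriction estimate of Du and Zhang \cite{DZ}.

Second, the usual limit $\tau\to\infty$ does not recover a Fourier transform, because the second term of the Born series can diverge. We keep this term and compute its average. An averaging lemma, similar in spirit to \cite{GLPS}, then shows that $\log(\gamma_1/\gamma_2)$ has more than one derivative in $L^2$, although neither conductivity need have one. This extra regularity allows us to pass to the limit.

\medskip
\noindent\underline{\textsc{Notation}}.
The letters $c$ and $C$ denote small and large positive constants depending only on $n$. Constants implied by $\lesssim$ may also depend on $\epsilon$, on the ball $B_0$ fixed below, and on the conductivities. We put $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and call the support of $\widehat f$ the \emph{spectrum} of $f$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and $\partial$ is any first order partial derivative.

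Given $T\ge2$, let $\tau$ be uniformly distributed on $[T,2T]$, and let $(\omega,\omega',e)$ be an independent, uniformly distributed orthonormal triple in $\R^n$. We write $\E$ for the expectation, $\Pi=\operatorname{span}(\omega,\omega')$, $\xi_\Pi$ for the orthogonal projection of $\xi$ to $\Pi$, and $\xi^\perp=\xi-(\xi\cdot\omega)\omega$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\noindent Here we reduce the theorem to three propositions, which are proved in the later sections.

The symbol of $e^{-\tau\omega\cdot x}\Delta e^{\tau\omega\cdot x}$ is
\[
 p(\xi)=\tau^2-|\xi|^2+2i\tau\omega\cdot\xi .
\]
Let $X$ and its dual $X^*$ be the spaces with norms $\|(|p|+\tau)^{1/2}\widehat u\|_2$ and $\|(|p|+\tau)^{-1/2}\widehat u\|_2$. Since $|\xi|^2\le\tau^2+|p|$,
\begin{equation}\label{XH1}
 \tau\|u\|_2+\|\nabla u\|_2\lesssim\tau^{1/2}\|u\|_X .
\end{equation}
For a distribution $h$, we write $\|h\|_{X\to X^*}$ for the norm of multiplication by $h$.

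\begin{prop}\label{prop:bil}
Let $n\in\{3,4\}$ or assume $\mathds K(n)$. If $f$ is supported in a fixed ball $B_0$, then
\begin{equation}\label{gain}
 \E\|\partial f\|_{X\to X^*}\lesssim T^{-c}\|f\|_\infty .
\end{equation}
If $\mathds K(n)$ holds, then also
\begin{equation}\label{crit}
 \E\|\partial f\|_{X\to X^*}\lesssim\|f\|_n .
\end{equation}
\end{prop}

\noindent The proof occupies Sections \ref{sec:prelim}--\ref{sec:high}.

Let $\gamma_1,\gamma_2$ be as in Theorem \ref{thm:main}. We may assume $3/4\le\alpha<1$. Write $\gamma_j=e^{2\phi_j}$ and
\[
 \delta=\phi_1-\phi_2,\qquad \Phi=\phi_1+\phi_2 .
\]
For continuous conductivities, and for those in $W^{1,1}$, the map $\Lambda_\gamma$ determines $\gamma|_{\partial\Omega}$ \cite{B2}. Hence $\delta=0$ on $\partial\Omega$. We extend $\delta$ by zero and $\phi_2$ to a compactly supported $C^\alpha$ function, and this extends $\phi_1$. Let $B_0$ be a ball containing the $1$-neighborhood of $\Omega$ and of the supports.

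Let $\phi_j^T$ be the standard mollification of $\phi_j$ at the scale $T^{-4}$, and put
\[
 F_j=\nabla\phi_j^T,\qquad A=T^{4(1-\alpha)}\le T .
\]
Then
\begin{equation}\label{moll}
 \|F_j\|_\infty\lesssim A,\qquad \|\phi_j-\phi_j^T\|_\infty\lesssim T^{-3}.
\end{equation}
Let $\ell(t)$ be the Lipschitz function equal to $0$ for $t\le\frac14$, to $2-\frac1{2t}$ for $\frac14\le t\le\frac12$, and to $1$ for $t\ge\frac12$. We define
\[
 \ell_\Pi(\xi)=\ell\big(T|\xi_\Pi|/|\xi|^2\big),\qquad
 Y_\Pi=F_1\cdot\ell_\Pi(D)F_1-F_2\cdot\ell_\Pi(D)F_2 .
\]
The function $Y_\Pi$ is supported in $B_0$, and $\|Y_\Pi\|_2+\|\widehat{Y_\Pi}\|_\infty\lesssim A^2$.

\begin{prop}\label{prop:born}
If $1\le K\le T$ and $0<\kappa\le K$, then
\begin{equation}\label{born}
 \E\big|\kappa^2\widehat\delta(\kappa e)-\widehat{Y_\Pi}(\kappa e)\big|\lesssim K^CA^4T^{-c}.
\end{equation}
\end{prop}

\noindent This is proved in Section \ref{sec:born}. It is the only step that uses the equality of the boundary data in the interior.

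\begin{prop}\label{prop:avg}
There is $\sigma=\sigma(n)\in(0,1/2)$ such that, for $K\ge1$,
\begin{equation}\label{avg}
 \int_0^K\E\big|\widehat{Y_\Pi}(\kappa e)\big|^2\kappa^{n-1}d\kappa\lesssim A^4K^{2-2\sigma}.
\end{equation}
\end{prop}

\noindent This is proved in Section \ref{sec:avg}. The bound with $\sigma=0$ is immediate, but it would not be enough.

\medskip

We first improve the regularity of $\delta$. The random variable in \eqref{born} is $O(K^2+A^2)$, so its second moment is $O(K^CA^6T^{-c})$. Together with \eqref{avg} this gives
\begin{equation}\label{combine}
 \int_{|k|\le K}|k|^4|\widehat\delta(k)|^2dk\lesssim A^4K^{2-2\sigma}+K^CA^6T^{-c}.
\end{equation}
Fix $N=N(n)\ge1$ with $cN\ge C\ge1$ for the constants in \eqref{combine}, and set
\[
 \alpha_n=1-\frac{\sigma}{48N}.
\]
Take $T=K^N$. For $\alpha>\alpha_n$ we have $A^6\le K^{\sigma/2}$, so the right side of \eqref{combine} is $O(K^{2-3\sigma/2})$. Summing over dyadic $K$ we obtain
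\begin{equation}\label{reg}
 \nabla\delta\in H^s,\qquad s:=\sigma/2 .
\end{equation}
Since $1-\alpha<s<\alpha$, we also have $\nabla\phi_j\in H^{-s}$.

Next we fix $\kappa$ and let $T\to\infty$. With $\delta^T=\phi_1^T-\phi_2^T$,
\[
 \widehat{Y_\Pi}(k)=(2\pi)^{-n}\int\ell_\Pi(\xi)\Big(\widehat{\nabla\delta^T}(\xi)\cdot\widehat{F_1}(k-\xi)+\widehat{F_2}(\xi)\cdot\widehat{\nabla\delta^T}(k-\xi)\Big)d\xi .
\]
Here $\ell_\Pi\to1$ almost everywhere, and \eqref{reg} provides an integrable majorant. Hence $\widehat{Y_\Pi}(k)$ converges to the Fourier transform of the distribution $\nabla\Phi\cdot\nabla\delta$. By the choice of $\alpha_n$ we have $A^4T^{-c}\to0$. So \eqref{born} and Fatou's lemma give $-\Delta\delta=\nabla\Phi\cdot\nabla\delta$, that is,
\begin{equation}\label{limit}
 \int\nabla\delta\cdot\nabla\varphi=\langle\nabla\Phi,\varphi\nabla\delta\rangle,\qquad\varphi\in C_c^\infty .
\end{equation}

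Multiplication by a $C^{\alpha'}$ function is bounded on $H^s$ when $\alpha'>s$. By mollification, \eqref{limit} therefore extends to compactly supported $\varphi\in H^1\cap C^\alpha$. Let $\Phi_t$ be the mollification of $\Phi$ at the scale $t$, and take $\varphi=e^{\Phi_t}\delta$. Then
\[
 \int e^{\Phi_t}|\nabla\delta|^2=\big\langle\nabla(\Phi-\Phi_t),e^{\Phi_t}\delta\nabla\delta\big\rangle
 \lesssim\|\nabla(\Phi-\Phi_t)\|_{H^{-s}}\|\nabla\delta\|_{H^s}.
\]
The right side tends to zero with $t$. Thus $\delta=0$, which proves Theorem \ref{thm:main}.

\section{Preliminaries for the bilinear estimate}\label{sec:prelim}

\subsection{Reduction to dyadic pieces}
For $0<\mu\le1$ let
\[
 N_\mu=\big\{\xi:\big|1-|\xi|^2+2i\omega\cdot\xi\big|\le\mu\big\}.
\]
For $\mu\le\nu\le1$ we define
\[
 \cB_{\mu,\nu}(h)=(\mu\nu)^{-1/2}\sup\Big|\int hu\bar v\Big|,
\]
where $u,v$ run over the unit vectors of $L^2$ with spectra in $N_\mu$ and $N_\nu$ respectively. This is a function of $\omega$. The spectrum of $u\bar v$ lies in $\{|k|\le3,\ |k\cdot\omega|\le\nu\}$. Given $f$, put $g(x)=\tau^{-1}f(x/\tau)$, so that
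\begin{equation}\label{scal}
 \|g\|_q=\tau^{n/q-1}\|f\|_q .
\end{equation}

\begin{lem}\label{lem:red}
We have $\|u\|_{2n/(n-2)}\lesssim\|u\|_X$, and
\[
 \|\partial f\|_{X\to X^*}\lesssim\sum_{T^{-1}\le\mu\le\nu\le1}\cB_{\mu,\nu}(\partial g)+\min\big(T^{-1/2}\|f\|_\infty,\|f\|_n\big),
\]
where $\mu$ and $\nu$ are dyadic.
\end{lem}

\begin{proof}
The decomposition is that of \cite{H}. Rescale by $\tau$. Then $f$ becomes $g$, and the weight defining $X$ becomes $|1-|\xi|^2+2i\omega\cdot\xi|+\tau^{-1}$. Write $u=u_\infty+\sum u_\mu$ by restricting $\widehat u$ to the complement of $N_1$, to the sets $N_\mu\setminus N_{\mu/2}$, and to $N_\mu$ for the smallest $\mu$. Then
\[
 \|u_\infty\|_{H^1}+\mu^{1/2}\|u_\mu\|_2\lesssim\|u\|_X,\qquad \|u\|_{H^1}\lesssim\tau^{1/2}\|u\|_X .
\]
The Stein--Tomas theorem gives $\|u_\mu\|_{2(n+1)/(n-1)}\lesssim\mu^{1/2}\|u_\mu\|_2$. Since $N_\mu$ lies in a box of volume $O(\mu)$, Bernstein's inequality yields
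\[
 \|u_\mu\|_{2n/(n-2)}+\|\nabla u_\mu\|_{2n/(n-2)}\lesssim\mu^{\frac1{n(n+1)}}\|u\|_X .
\]
This is summable in $\mu$, and Sobolev's inequality applies to $u_\infty$. The first claim follows.

Decompose $v$ in the same way in $\int g\,\partial(u\bar v)$. By these estimates and H\"older's inequality, the terms containing $u_\infty$ or $v_\infty$ contribute $O(\min(\tau^{1/2}\|g\|_\infty,\|g\|_n))\|u\|_X\|v\|_X$. The other terms are controlled by $\cB_{\mu,\nu}(\partial g)$; the case $\mu>\nu$ is symmetric because $N_\mu=-N_\mu$.
\end{proof}

There are $O(\log^2T)$ terms in the sum. To prove \eqref{gain} it is thus enough to show that
\begin{equation}\label{goal}
 \E\,\cB_{\mu,\nu}(\partial g)\lesssim T^{-c}\quad\text{when }\|f\|_\infty=1\text{ and }T^{-1}\le\mu\le\nu\le1 .
\end{equation}
Integration by parts and \eqref{scal} give the trivial bound
\begin{equation}\label{triv}
 \cB_{\mu,\nu}(\partial g)\lesssim T^{-1}(\mu\nu)^{-1/2}.
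\end{equation}

\subsection{Averages along tubes}
Fix a radial $\beta\in C_c^\infty(\R^n)$ equal to $1$ on $\{|\xi|\le4\}$. For $L\ge1$ let $P_L$ be the Fourier multiplier with symbol $\beta(L(\xi\cdot\omega)\omega+\xi^\perp)$. Its kernel $\psi_L$ satisfies
\begin{equation}\label{ker}
 |\psi_L(y)|\lesssim_ML^{-1}\langle y\rangle_L^{-M}\quad\text{for all }M,\qquad
 \langle y\rangle_L:=1+L^{-1}|y\cdot\omega|+|y^\perp| .
\end{equation}
In the definition of $\cB_{\mu,\nu}(h)$ we may replace $h$ by $P_{1/\nu}h$.

\subsection{Two restriction estimates}
We state both in the usual equivalent form for functions with spectrum in a thin neighborhood of the sphere. The first is the bilinear restriction theorem for $S^2$, which holds for exponents larger than $5/3$ \cite{T2,SL}. The polynomial dependence on $\lambda$ follows by parabolic rescaling \cite{TVV} and conjugation.

\begin{thm}\label{thm:tao}
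Let $S_1,S_2\subset S^2$ be caps of diameter at most $c\lambda$ with $\operatorname{dist}(S_1,\pm S_2)\ge\lambda$, and let $\nu\le c\lambda^2$. If the spectra of $u$ and $v$ lie in $O(\nu)$-neighborhoods of $S_1$ and $S_2$, then
\[
 \|uv\|_{L^{7/4}(\R^3)}\lesssim\lambda^{-C}\nu\|u\|_2\|v\|_2 .
\]
\end{thm}

The second is the weighted estimate for the sphere of Du and Zhang \cite[Section 2]{DZ}.

\begin{thm}\label{thm:dz}
Let $n-1\le d<n$ and $L,M\ge1$. Suppose that $0\le w\le1$ and $\int_{B(x,r)}w\le Mr^d$ for all $x\in\R^n$ and $1\le r\le L$. If the spectrum of $u$ lies in the $O(1/L)$-neighborhood of $S^{n-1}$, then
\[
 \int_{\R^n}|u|^2w\lesssim ML^{d/n-1+\epsilon}\|u\|_2^2 .
\]
\end{thm}

\section{Proof of Proposition \ref{prop:bil} in dimensions three and four}\label{sec:low}

\noindent In this section we prove \eqref{goal} for $n=3,4$. We write $\E_\omega$ for the average over $\omega$ alone.

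\begin{lem}\label{lem:HS}
Let $a=3/2$ if $n=3$ and $a=2$ if $n=4$. For every $h\in L^2$,
\[
 \E_\omega\,\cB_{\mu,\nu}(\partial h)^2\lesssim\mu\nu^{a-1}\|h\|_2^2 .
\]
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality on the Fourier side,
\[
 \mu\nu\,\cB_{\mu,\nu}(\partial h)^2\lesssim\int_{|k|\le3}|k|^2|\widehat h(k)|^2\,|N_\mu\cap(N_\nu-k)|\,dk .
\]
So it suffices to show that
\begin{equation}\label{inter}
 \E_\omega|N_\mu\cap(N_\nu-k)|\lesssim\mu^2\min(1,\nu/|k|)^a .
\end{equation}
Since $|N_\mu|\lesssim\mu^2$, we may assume $\mu\le1/4$ and $|k|\ge2\nu$. If $\xi\in N_\mu$ and $\xi+k\in N_\nu$, then
\[
 |k\cdot\omega|\le\nu,\qquad \big|2\xi\cdot k+|k|^2\big|\le2\nu .
\]
The first condition has probability $O(\nu/|k|)$ and implies $|k^\perp|\ge|k|/2$. Write $\xi=t\omega+r\theta$, where $\theta$ is a unit vector in $\omega^\perp$ and $|t|+|r-1|\lesssim\mu$. The second condition confines $\theta\cdot k^\perp$ to an interval of length $O(\nu)$. The set of such $\theta$ has measure $O((\nu/|k|)^{1/2})$ on the circle and $O(\nu/|k|)$ on the two-dimensional sphere. This proves \eqref{inter}.
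\end{proof}

\subsection{The case $n=3$}
By \eqref{scal} we have $\|g\|_2^2\lesssim T$. Lemma \ref{lem:HS} and \eqref{triv} give
\[
 \E\,\cB_{\mu,\nu}(\partial g)^2\lesssim\min\big(T\mu\nu^{1/2},\,T^{-2}(\mu\nu)^{-1}\big)\le\big(T^{-1}\nu^{-1/2}\big)^{1/2}\le T^{-1/4},
\]
which proves \eqref{goal}.

\subsection{The case $n=4$}
Let $\eta>0$ be small, and put $\nu_0=T^{-1+\eta}$ and $\lambda=T^{-6\eta}$. We may assume that $T$ is large. If $\nu\ge\nu_0$, then \eqref{goal} follows from \eqref{triv}. Otherwise $\cB_{\mu,\nu}\le T^\eta\cB_{\nu_0,\nu_0}$, and it suffices to prove
\begin{equation}\label{goal4}
 \E\,\cB_{\nu_0,\nu_0}(\partial g)\lesssim T^{-2\eta}.
\end{equation}
Using smooth radial cutoffs, write $g=g_0+g_1+g_2$ with spectra in $\{|k|\le2\lambda\}$, $\{\lambda\le|k|\le2-\lambda\}$ and $\{|k|\ge2-2\lambda\}$.

Since $\|\partial g_0\|_\infty\lesssim\lambda T^{-1}$, the contribution of $g_0$ is $O(\lambda)$.

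For $g_2$, only the frequencies with $||k|-2|\le2\lambda$ contribute. A fixed $\xi$ satisfies $||\xi|/\tau-2|\le2\lambda$ with probability $O(\lambda)$. So Lemma \ref{lem:HS} gives
\[
 \E\,\cB_{\nu_0,\nu_0}(\partial g_2)^2\lesssim\nu_0^2T^2\,\E\int_{||\xi|/\tau-2|\le2\lambda}|\widehat f(\xi)|^2d\xi\lesssim\nu_0^2T^2\lambda=T^{-4\eta}.
\]

Consider $g_1$. We cut the spectra of $u$ and $v$ into $O(\lambda^{-C})$ angular sectors in the variable $\xi^\perp$, of width a small multiple of $\lambda$. A pair of sectors contributes only if $|\xi\pm\xi'|\gtrsim\lambda$ for $\xi$ in the first and $\xi'$ in the second. For such a pair we apply Theorem \ref{thm:tao} on each hyperplane $x\cdot\omega=t$, and then Bernstein's inequality in $t$. This gives
\[
 \|u\bar v\|_{7/4}\lesssim\lambda^{-C}\nu_0\|u\|_{L^{7/2}_tL^2}\|v\|_{L^{7/2}_tL^2}\lesssim\lambda^{-C}\nu_0^{1+3/7}.
\]
If $h$ has spectrum in $\{|k|\ge\lambda\}$, then
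\[
 \E_\omega\|P_{1/\nu_0}h\|_r^r\lesssim(\nu_0/\lambda)\|h\|_r^r,\qquad 2\le r<\infty .
\]
Indeed, after inserting a smooth cutoff to $|k|\gtrsim\lambda$, this follows by interpolation between Plancherel's theorem and the trivial $L^\infty$ bound. Take $r=7/3$. By H\"older's inequality and \eqref{scal},
\[
 \E\,\cB_{\nu_0,\nu_0}(\partial g_1)\lesssim\lambda^{-C}\nu_0^{6/7}T^{5/7}\le T^{-1/7+C\eta}.
\]
For small $\eta$ the three bounds imply \eqref{goal4}.

\section{Proof of Proposition \ref{prop:bil} from the Kakeya estimate}\label{sec:high}

\noindent Throughout this section we assume $\mathds K(n)$. We will prove that
\begin{equation}\label{dyad}
 \|\cB_{\mu,\nu}(\partial g)\|_{L^n_\omega}\lesssim\mu^c\|g\|_n,\qquad0<\mu\le\nu\le1 .
\end{equation}
This bound is summable over dyadic $\mu\le\nu$, so Lemma \ref{lem:red} gives \eqref{crit}. Moreover $\min(\mu^c,T^{-1}\mu^{-1})\le T^{-c/(1+c)}$, so \eqref{dyad} and \eqref{triv} give \eqref{goal}.

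Define
\[
 \cK_Lh(\omega)=\sup_xL^{-1}\int\langle x-y\rangle_L^{-n-1}|h(y)|\,dy .
\]
Covering $\R^n$ by parallel tubes, we obtain from \eqref{K} that
\begin{equation}\label{KL}
 \|\cK_Lh\|_{L^n_\omega}\lesssim L^{-1+\epsilon}\|h\|_n .
\end{equation}
We need a localized form of this estimate.

\begin{lem}\label{lem:loc}
Let $(S_i)_{i\in\mathbb Z^m}$, $m\le n$, be a partition of $\R^n$, and let $\Theta\subset S^{n-1}$. Suppose that $|i-j|\lesssim\langle x-y\rangle_L$ whenever $x\in S_i$, $y\in S_j$ and $\omega\in\Theta$. Then
\[
 \int_\Theta\sum_i\sup_{S_i}|P_Lh|^n\,d\omega\lesssim L^{-n+\epsilon}\|h\|_n^n .
\]
\end{lem}

\begin{proof}
By \eqref{ker}, $\sup_{S_i}|P_Lh|\lesssim\sum_j(1+|i-j|)^{-n-1}\cK_L(h1_{S_j})$. Apply Young's inequality in $i$, and then \eqref{KL} to each $h1_{S_j}$.
\end{proof}

\subsection{A gain when $\mu$ is much smaller than $\nu$}

\begin{lem}\label{lem:unb}
For $\mu\le\nu\le1$,
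\[
 \|\cB_{\mu,\nu}(h)\|_{L^n_\omega}\lesssim\mu^{-\epsilon}(\mu/\nu)^{\frac1{2(n+1)}}\|h\|_n .
\]
\end{lem}

\begin{proof}
Put $L=1/\nu$ and $M=1/\mu$. Let $Q$ run over a tiling of $\R^n$ by cubes of side $L$, and define
\[
 a=L\Big(\sum_Q\sup_Q|P_Lh|^n\Big)^{1/n},\qquad b=M\cK_Mh .
\]
By Lemma \ref{lem:loc} and \eqref{KL}, we have $\|a+b\|_{L^n_\omega}\lesssim M^\epsilon\|h\|_n$.

Let $u$ be a unit vector with spectrum in $N_\mu$. Since $u=P_Mu$, we have $|u|^2\lesssim|\psi_M|*|u|^2$. Since $|\psi_L|*|\psi_M|\lesssim M^{-1}\langle\cdot\rangle_M^{-n-1}$, it follows that
\begin{equation}\label{one}
 \int|P_Lh||u|^2\lesssim b/M .
\end{equation}
Next let $\chi_Q$ be a Schwartz function adapted to $Q$, with $|\chi_Q|\ge1$ on $Q$ and spectrum in $B(0,\nu)$. A ball of radius $\nu$ meets $N_\mu$ in a set of measure $O(\mu^2\nu^{n-2})$. Applying the Cauchy--Schwarz inequality to $\widehat{\chi_Q}*\widehat u$, we get
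\begin{equation}\label{two}
 \int_Q|u|^2\lesssim(L/M)^2 .
\end{equation}

For $0<t\le1$ there are at most $t^{-n}$ cubes on which $\sup|P_Lh|>ta/L$. We use \eqref{two} on these cubes and \eqref{one} on the rest. This gives
\[
 \|(P_Lh)u\|_2^2\lesssim\frac1{LM}\Big(t^{-n}a^2\frac LM+tab\Big).
\]
Choosing $t=(L/M)^{1/(n+1)}$ proves the lemma.
\end{proof}

\subsection{A gain from oscillation}
When $\mu\sim\nu$, Lemma \ref{lem:unb} gives nothing beyond \eqref{KL}. The gain in this case comes from the following observation. The part of $h$ with frequency $k$ survives in $P_Lh$ only if $\omega$ is nearly orthogonal to $k$. The tubes of direction $\omega$ then stay in slabs orthogonal to $k$, while the wave $u$ crosses these slabs.

\begin{lem}\label{lem:core}
Let $0<\lambda\le1$ and $L\ge2$. Let $J\subset B(0,5)$ be a ball of radius $c\lambda^2$, and let $\Gamma\subset\{||\xi|^2-1|\le1/L\}$ satisfy
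\begin{equation}\label{trans}
 \xi\cdot k\le-\lambda^2/8\qquad\text{for all }\xi\in\Gamma,\ k\in2J .
\end{equation}
If the spectrum of $h$ lies in $J$, then
\[
 \Big\|\sup_u\|(P_Lh)u\|_2\Big\|_{L^n_\omega}\lesssim\lambda^{-1}L^{-1-c}\|h\|_n ,
\]
where $u$ runs over the unit vectors of $L^2$ with spectrum in $\Gamma$.
\end{lem}

\begin{proof}
We linearize the supremum by a measurable choice $u=u_\omega$, and write $H=P_Lh$ and $\theta=1/(2n)$. Fix an even Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $B(0,2)$ and spectrum in the unit ball. For dyadic $1\le r\le L$ put $\varphi_r=r^{-n}\varphi(\cdot/r)$ and
\[
 I_r^2=\int(|H|^2*\varphi_r)|u|^2=\int|H|^2d\varrho,\qquad d\varrho=(|u|^2*\varphi_r)\,dx .
\]

\emph{Step 1.} We claim that
\begin{equation}\label{Ir}
 \|I_r\|_{L^n_\omega}\lesssim\lambda^{-1}r^{-\theta}L^{-1+\epsilon}\|h\|_n .
\end{equation}
If $r\le C\lambda^{-2}$ this follows from \eqref{KL}, so assume $r>C\lambda^{-2}$. Use a smooth periodic partition of unity to write $h=\sum_kh_k$, where $k\in r^{-1}\mathbb Z^n\cap2J$ and the spectrum of $h_k$ lies within $O(1/r)$ of $k$. The square function estimate for congruent cubes gives
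\begin{equation}\label{sq}
 \Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_n\lesssim\|h\|_n .
\end{equation}
We have $P_Lh_k=0$ unless $\omega\in\Theta_k:=\{\omega:|k\cdot\omega|\le C/r\}$. The measure $\varrho$ has mass $O(1)$ and spectrum in $B(0,1/r)$. Therefore
\begin{equation}\label{orth}
 I_r\lesssim\Big(\int\sum_k|P_Lh_k|^2d\varrho\Big)^{1/2}\lesssim\big\|(1_{\Theta_k}P_Lh_k)_k\big\|_{L^n(d\varrho;\ell^2)} .
\end{equation}

We estimate the linear operator $(h_k)\mapsto(1_{\Theta_k}P_Lh_k)$ from $L^n(\R^n;\ell^q)$ to $L^n(d\varrho\,d\omega;\ell^q)$, now acting on arbitrary sequences. For $q=1$ its norm is $O(L^{-1+\epsilon})$, because $\sum_k|P_Lh_k|\lesssim\cK_L(\sum_k|h_k|)$.

For $q=n$, fix $k$ and consider the slabs
\[
 S_i=\{x:iL/r\le x\cdot k<(i+1)L/r\},\qquad i\in\mathbb Z .
\]
By \eqref{trans}, a line parallel to $k$ meets $\Gamma$ in a set of length $O(|k|L^{-1}\lambda^{-2})$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the integral of $|u|^2$ over any hyperplane orthogonal to $k$ obeys the same bound. Hence
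\[
 \varrho(S_i)\lesssim(r\lambda^2)^{-1}.
\]
For $\omega\in\Theta_k$ we have $|y\cdot k|\lesssim r^{-1}|y\cdot\omega|+|y^\perp|\le(L/r)\langle y\rangle_L$. So Lemma \ref{lem:loc} applies to these slabs, and
\[
 \int_{\Theta_k}\int|P_Lh_k|^nd\varrho\,d\omega\lesssim(r\lambda^2)^{-1}L^{-n+\epsilon}\|h_k\|_n^n .
\]
Thus the norm for $q=n$ is $O((r\lambda^2)^{-1/n}L^{-1+\epsilon})$. By interpolation, the norm for $q=2$ is $O((r\lambda^2)^{-1/(2n-2)}L^{-1+\epsilon})$. With \eqref{sq} and \eqref{orth} this proves \eqref{Ir}.

\emph{Step 2.} Put $a=\|H\|_\infty+\sum_rr^\theta I_r$. By \eqref{KL} and \eqref{Ir},
\begin{equation}\label{abound}
 \|a\|_{L^n_\omega}\lesssim\lambda^{-1}L^{-1+\epsilon}\|h\|_n .
\end{equation}
Fix $\omega$ with $a>0$. Let $r_0=L^{1/(2n)}$ and
\[
 Z=\bigcup_{r_0\le r\le L}\big\{|H|^2*\varphi_r>r^{-\theta}a^2\big\}.
\]
Chebyshev's inequality gives $\int_Z|u|^2\le\sum_{r\ge r_0}r^\theta a^{-2}I_r^2\lesssim r_0^{-\theta}$.

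Consider the weight $w=a^{-2}|H|^21_{\R^n\setminus Z}\le1$. Suppose that a ball of dyadic radius $r\in[r_0,L]$ contains a point $x\notin Z$. Then the integral of $w$ over this ball is at most
\[
 a^{-2}r^n(|H|^2*\varphi_r)(x)\le r^{n-\theta}.
\]
For smaller balls we use $w\le1$. So Theorem \ref{thm:dz} applies with $d=n-\theta$ and $M\sim r_0^\theta$, and we obtain
\[
 \|Hu\|_2^2\lesssim a^2\big(r_0^{-\theta}+r_0^\theta L^{-\theta/n+\epsilon}\big)\lesssim a^2L^{-\theta/(2n)+\epsilon}.
\]
Together with \eqref{abound}, this proves the lemma.
\end{proof}

\subsection{Proof of the estimate \eqref{dyad}}
Suppose first that the spectrum of $h$ lies in $\{\lambda\le|k|\le4\}$ and that $\nu\le\lambda^2/4$. We claim that
\begin{equation}\label{bal}
 \|\cB_{\nu,\nu}(h)\|_{L^n_\omega}\lesssim\lambda^{-C}\nu^c\|h\|_n .
\end{equation}
Decompose $h$ smoothly into $O(\lambda^{-C})$ pieces with spectra in balls $J$ of radius $c\lambda^2$. Decompose $u$ by intersecting $\{||\xi|^2-1|\le\nu\}$ with a fixed grid of cubes of side $c\lambda^2$, and call the resulting sets $\Gamma$. A pair $(J,\Gamma)$ contributes to $\int hu\bar v$ only if $||\xi+k|^2-1|\le\nu$ for some $\xi\in\Gamma$ and some $k\in J$ with $|k|\ge\lambda$. In that case
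\[
 \xi\cdot k\le-|k|^2/2+\nu\le-\lambda^2/4,
\]
so \eqref{trans} holds. Lemma \ref{lem:core} with $L=1/\nu$ gives \eqref{bal}.

Now let $\eta>0$ be small and put $\lambda=\mu^\eta$. We may replace $\partial g$ by its smooth truncation $h$ to $\{|k|\le4\}$, which satisfies $\|h\|_n\lesssim\|g\|_n$. If $\mu/\nu\le\mu^\eta$, or if $\mu\sim1$, then \eqref{dyad} follows from Lemma \ref{lem:unb}.

Otherwise $\nu\le\mu^{1-\eta}\le\lambda^2/4$. Split $h=h'+h''$ smoothly, with spectra in $\{|k|\le2\lambda\}$ and $\{\lambda\le|k|\le4\}$. Because of the derivative, $\|h'\|_n\lesssim\lambda\|g\|_n$. We apply Lemma \ref{lem:unb} to $h'$. For $h''$ we use $\cB_{\mu,\nu}\le(\nu/\mu)^{1/2}\cB_{\nu,\nu}$ and \eqref{bal}. Thus
\[
 \|\cB_{\mu,\nu}(h)\|_{L^n_\omega}\lesssim\big(\mu^{\eta-\epsilon}+\mu^{c(1-\eta)-C\eta}\big)\|g\|_n .
\]
Taking first $\eta$ and then $\epsilon$ small gives \eqref{dyad}. This completes the proof of Proposition \ref{prop:bil}.

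\section{Proof of Proposition \ref{prop:born}}\label{sec:born}

\noindent We may assume that $T$ is large. Let $k=\kappa e$ and $B_1=2B_0$, and put
\[
 h_j=\dv F_j,\qquad q_j=h_j+|F_j|^2,\qquad b_j=e^{2(\phi_j-\phi_j^T)}-1 .
\]

\subsection{The Born series}
For $W,W'\in H^1(B_1)$ we have
\begin{equation}\label{form}
 \int_{B_1}\gamma_j\nabla(e^{-\phi_j^T}W)\cdot\nabla(e^{-\phi_j^T}W')=\int_{B_1}\nabla W\cdot\nabla W'+V_j(W,W'),
\end{equation}
where
\[
 V_j(W,W')=\int q_jWW'+\int b_j(\nabla W-F_jW)\cdot(\nabla W'-F_jW').
\]
We call $W$ a \emph{$j$-solution} if \eqref{form} vanishes for all $W'\in H^1_0(B_1)$.

Since $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ and $\gamma_1=\gamma_2$ outside $\Omega$, a solution of $\dv(\gamma_1\nabla u)=0$ in $B_1$ becomes a solution for $\gamma_2$ after a modification inside $\Omega$. So the two Dirichlet-to-Neumann maps on $\partial B_1$ agree. As $\phi_j^T=0$ near $\partial B_1$, we conclude that
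\begin{equation}\label{aless}
 V_1(W_1,W_2)=V_2(W_1,W_2)
\end{equation}
whenever $W_j$ is a $j$-solution for $j=1,2$.

Define $\cV_j:X\to X^*$ by $\langle\cV_jw,w'\rangle=V_j(e^{\tau\omega\cdot x}w,e^{-\tau\omega\cdot x}w')$. Fix $\chi\in C_c^\infty$ equal to $1$ on $B_1$. By \cite[Lemma 2.2]{HT}, the operator $G=\chi p(D)^{-1}\chi$ maps $X^*$ to $X$ with norm $O(1)$. Put
\[
 \xi_1=-\frac k2+\rho\omega',\qquad\xi_2=-\frac k2-\rho\omega',\qquad\rho=\sqrt{\tau^2-\kappa^2/4},\qquad E_i=\chi e^{ix\cdot\xi_i}.
\]
Then $p(\pm\xi_i)=0$ and $\|E_i\|_X\lesssim T^{1/2}$.

Suppose that $\|G\|\|\cV_j\|\le1/2$ for $j=1,2$. With $t$ denoting the transpose, the functions
\[
 W_1=e^{\tau\omega\cdot x}(I-G\cV_1)^{-1}E_1,\qquad W_2=e^{-\tau\omega\cdot x}(I-G^t\cV_2^t)^{-1}E_2
\]
are a $1$-solution and a $2$-solution. We insert them in \eqref{aless} and use the identity
\[
 (I-\cV_2G)^{-1}(\cV_1-\cV_2)(I-G\cV_1)^{-1}=\cV_1(I-G\cV_1)^{-1}-(I-\cV_2G)^{-1}\cV_2 .
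\]
This gives
\begin{equation}\label{tt}
 t_1=t_2,\qquad\text{where}\quad t_j:=\sum_{m\ge0}\langle\cV_j(G\cV_j)^mE_1,E_2\rangle .
\end{equation}

\subsection{Removing the higher terms}
Let
\[
 p_0(\xi)=-|\xi|^2-2\tau\omega'\cdot\xi+2i\tau\omega\cdot\xi .
\]
Note that $p(\xi+\xi_i)$ is given by the same formula with $\xi_i$ in place of $\tau\omega'$.

\begin{lem}\label{lem:mom}
For $1\le r\le3/2$ and $i=1,2$,
\[
 \E|p(\xi+\xi_i)|^{-r}=\E|p_0(\xi)|^{-r}\lesssim\big(|\xi|(|\xi|+T)\big)^{-r}.
\]
\end{lem}

\begin{proof}
For fixed $\tau$, both $(\omega,\xi_i/\tau)$ and $(\omega,\omega')$ are uniformly distributed orthonormal pairs. So both symbols are distributed like $|\xi|(2z-|\xi|)$, where $z\in\mathbb C$ is the projection to a fixed plane of the random point $\tau\omega$. We have $|z|\le2T$, and the density of $z$ is $O(T^{-2})$. The bound follows since $r<2$.
\end{proof}

In particular,
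\begin{equation}\label{rhs}
 \E\|h_jE_i\|_{X^*}^2\lesssim\int\frac{|\xi|}{|\xi|+T}|\widehat{F_j}(\xi)|^2d\xi\lesssim A^2 .
\end{equation}
By \eqref{XH1} and \eqref{moll}, the part of $\cV_j$ containing $b_j$ has norm $O(T^{-2})$. Hence
\[
 \|\cV_j-h_j\|_{X\to X^*}\lesssim A^2T^{-1},\qquad\langle\cV_jE_1,E_2\rangle=\widehat{q_j}(k)+O(T^{-1}).
\]
By \eqref{gain} we have $\E\|\cV_j\|\lesssim A^2T^{-2c_1}$ for some $c_1=c_1(n)\in(0,1/2]$. Let $\mathcal G$ be the event that $\|\cV_1\|,\|\cV_2\|\le T^{-c_1}$. Its complement has probability $O(A^2T^{-c_1})$.

Put $d=A^2+\sum_{i,j}\|h_jE_i\|_{X^*}$, so that $\E d^2\lesssim A^4$. Then $\cV_jE_1$ and $\cV_j^tE_2$ have norm $O(d)$ in $X^*$, and they differ from $h_jE_1$ and $h_jE_2$ by $O(T^{-1/2}d)$. On $\mathcal G$, the terms with $m\ge2$ in \eqref{tt} therefore sum to $O(T^{-c_1}d^2)$, and
\begin{equation}\label{second}
 t_j=\widehat{q_j}(k)+(2\pi)^{-n}\int\frac{\widehat{h_j}(\xi)\widehat{h_j}(k-\xi)}{p(\xi+\xi_1)}\,d\xi+O(T^{-c_1}d^2).
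\end{equation}

\subsection{The average of the second term}
Let $F_j^*(\xi)=\sup_{|k'|\le K}|\widehat{F_j}(k'-\xi)|$. Since $F_j$ is supported in $B_0$, we have $\|F_j^*\|_2\lesssim K^{n/2}A$. Since $F_j$ is a gradient,
\[
 \widehat{h_j}(\xi)\widehat{h_j}(k-\xi)=|\xi|^2\widehat{F_j}(\xi)\cdot\widehat{F_j}(k-\xi)+O\big(K|\xi||\widehat{F_j}(\xi)|F_j^*(\xi)\big).
\]
Also $|\xi_1-\tau\omega'|\le K$, which implies
\[
 \Big|\frac1{p(\xi+\xi_1)}-\frac1{p_0(\xi)}\Big|\lesssim(K|\xi|)^{1/2}\big(|p(\xi+\xi_1)|^{-3/2}+|p_0(\xi)|^{-3/2}\big).
\]
By Lemma \ref{lem:mom}, the integrand in \eqref{second} can thus be replaced by $|\xi|^2p_0(\xi)^{-1}\widehat{F_j}(\xi)\cdot\widehat{F_j}(k-\xi)$, with an error in the integral of expectation $O(K^CA^2T^{-1/2})$. By \eqref{moll},
\[
 \widehat{q_j}(k)=-\kappa^2\widehat{\phi_j}(k)+\widehat{|F_j|^2}(k)+O(K^2T^{-3}).
\]
We therefore define
\[
 Z_j=(2\pi)^{-n}\int\Big(1+\frac{|\xi|^2}{p_0(\xi)}\Big)\widehat{F_j}(\xi)\cdot\widehat{F_j}(k-\xi)\,d\xi,\qquad
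 \mathcal D=\kappa^2\widehat\delta(k)-Z_1+Z_2 .
\]
From \eqref{tt} and \eqref{second} we get $\E(1_{\mathcal G}|\mathcal D|)\lesssim K^CA^4T^{-c_1}$. Lemma \ref{lem:mom} and Minkowski's inequality give $(\E|\mathcal D|^{3/2})^{2/3}\lesssim K^CA^2$. Using H\"older's inequality on the complement of $\mathcal G$, we obtain
\begin{equation}\label{Dbound}
 \E|\mathcal D|\lesssim K^CA^4T^{-c_1/3}.
\end{equation}

Finally we condition on $e$ and $\Pi$. Then $p_0(\xi)=-|\xi|^2+2\tau|\xi_\Pi|e^{i\vartheta}$, where $\vartheta$ is uniform on the circle and independent of $\tau$. By Cauchy's formula,
\[
 \frac1{2\pi}\int_0^{2\pi}\Big(1+\frac{|\xi|^2}{p_0(\xi)}\Big)d\vartheta=
 \begin{cases}1,&2\tau|\xi_\Pi|>|\xi|^2,\\0,&2\tau|\xi_\Pi|<|\xi|^2.\end{cases}
\]
The average of the right side over $\tau\in[T,2T]$ is $\ell_\Pi(\xi)$. Hence the conditional expectation of $\mathcal D$ is $\kappa^2\widehat\delta(k)-\widehat{Y_\Pi}(k)$, and \eqref{born} follows from \eqref{Dbound}.

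\section{Proof of Proposition \ref{prop:avg}}\label{sec:avg}

\noindent For a family $y=(y_\Pi)$ of functions supported in $B_0$, write
\[
 \mathcal N(y)^2=\int_0^K\E|\widehat{y_\Pi}(\kappa e)|^2\kappa^{n-1}d\kappa .
\]
Given $\Pi$, the vector $e$ is uniform on the unit sphere of $\Pi^\perp$. The restriction of $\widehat{y_\Pi}$ to $\Pi^\perp$ is the Fourier transform of the integral of $y_\Pi$ along $\Pi$. By polar coordinates and Plancherel's theorem in $\Pi^\perp$,
\begin{equation}\label{trace}
 \mathcal N(y)^2\lesssim\E\int_{\Pi^\perp\cap\{|k|\le K\}}|\widehat{y_\Pi}(k)|^2|k|^2dk\lesssim K^2\,\E\|y_\Pi\|_2^2 .
\end{equation}

We improve on this by smoothing $Y_\Pi$ in the variable $\Pi$. For $0<t\le1$, let $\widetilde Y_\Pi$ be the average of $Y_{R\Pi}$ over the rotations $R$ with $\|R-I\|\le t$. These rotations have Haar measure $\gtrsim t^m$, where $m=n(n-1)/2$. Thus
\[
 |\widehat{\widetilde Y_\Pi}(k)|^2\lesssim t^{-m}\int_{SO(n)}|\widehat{Y_{R\Pi}}(k)|^2dR .
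\]
The right side does not depend on $\Pi$. Integrating it over $k\in\R^n$, we get
\begin{equation}\label{smooth}
 \mathcal N(\widetilde Y)^2\lesssim t^{-m}A^4 .
\end{equation}

To estimate $Y-\widetilde Y$, fix $\xi\ne0$ and $R$ with $\|R-I\|\le t$, and put $\lambda=|\xi|/T$. The numbers $|\xi_\Pi|/|\xi|$ and $|\xi_{R\Pi}|/|\xi|$ differ by at most $t$. Hence
\[
 |\ell_\Pi(\xi)-\ell_{R\Pi}(\xi)|\lesssim\min(1,t/\lambda).
\]
Moreover, this difference vanishes unless $|\xi_\Pi|/|\xi|\le\lambda+t$, which has probability $O((\lambda+t)^2)$. It follows that $\E|\ell_\Pi(\xi)-\ell_{R\Pi}(\xi)|^2\lesssim t^2$, uniformly in $\xi$. By \eqref{moll} and Plancherel's theorem, $\E\|Y_\Pi-\widetilde Y_\Pi\|_2^2\lesssim t^2A^4$.

Combining this with \eqref{trace} and \eqref{smooth}, we have
\[
 \mathcal N(Y)^2\lesssim A^4(K^2t^2+t^{-m}).
\]
The choice $t=K^{-2/(m+2)}$ gives \eqref{avg} with $\sigma=2/(m+2)$.

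\section{Proof of Theorem \ref{thm:sob}}

\noindent Given \eqref{crit}, the argument is that of \cite{H}. By \cite{B2} we have $\delta\in W_0^{1,n}(\Omega)$. So $\phi_1$ and $\phi_2$ extend to bounded functions in $W^{1,n}(\R^n)$ which are supported in a ball $B_0$ and agree outside $\Omega$. We use the notation of Section \ref{sec:born} without mollifying. Thus $F_j=\nabla\phi_j\in L^n$, $b_j=0$, and $\cV_j$ is multiplication by $q_j$.

By \eqref{crit} and the embedding in Lemma \ref{lem:red},
\[
 \E\|\dv F_j\|_{X\to X^*}\lesssim\|F_j\|_n,\qquad
 \|V\|_{X\to X^*}+\|VE_i\|_{X^*}\lesssim\|V\|_{n/2}
\]
for every $V\in L^{n/2}(B_0)$. For smooth compactly supported $F_j$ and $V$, the left sides are $O(T^{-1/2})$ by \eqref{XH1}. By density they tend to zero in general as $T\to\infty$. The integral in \eqref{rhs} tends to zero as well.

Thus, for fixed $\kappa$, both $\|\cV_j\|$ and $\|q_jE_i\|_{X^*}$ tend to zero in probability. So \eqref{tt} holds with probability tending to one, and $t_j-\widehat{q_j}(\kappa e)\to0$ in probability. Hence $\widehat{q_1}(\kappa e)=\widehat{q_2}(\kappa e)$ for almost every $e$, and $q_1=q_2$. This means that
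\[
 \int\nabla\delta\cdot\nabla\varphi=\int\varphi\,\nabla\Phi\cdot\nabla\delta
\]
for all compactly supported $\varphi\in H^1\cap L^\infty$. Taking $\varphi=e^\Phi\delta$ gives $\int e^\Phi|\nabla\delta|^2=0$. Therefore $\gamma_1=\gamma_2$.

\end{document}
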